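\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Reaching the singular value from a Siegel disk]{Reaching the singular value from a Siegel disk, for all rotation numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a map with a Siegel disk and only one singular value other than the center. We prove that if this value is on the boundary of the disk, then an internal ray lands at it, with a universal estimate. Nothing is assumed on the rotation number, nor on the singularity, which may be a critical point of any order or be transcendental. As a consequence, every unbounded Siegel disk of an exponential map contains a curve to infinity, and has no periodic point on its boundary. Access to infinity was asked about by Baker and Dom\'inguez, and was known for fixed disks of bounded type.
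\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting}

Let $f$ be a holomorphic map fixing $0$ with multiplier $e^{2\pi i\theta}$, where $\theta$ is irrational. Suppose it has a Siegel disk $\Delta$ there, and let $h:\bbD\to\Delta$ be a conformal map with $h(0)=0$, so that $f(h(z))=h(e^{2\pi i\theta}z)$. The \textbf{internal rays} are the curves $r\mapsto h(re^{2\pi it})$. What stops the disk from being larger is the presence of singular values. Can one reach them from inside?

Ch\'eritat \cite{Ch} studied two classes of maps with a single free singular value: entire maps whose singular values lie in $\{0,1\}$, and the horn maps of parabolic implosion. He built a quasiconformal model, which shows that $\partial\Delta$ is a quasicircle through a critical point (see also \cite{CE}). There are two hypotheses. The number $\theta$ has bounded type, and the singularity met by the disk is a critical point, not a transcendental singularity. Both are needed to apply the Herman--\'Swi\c{a}tek theorem.

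The first hypothesis has been overcome for polynomials. Shishikura and Yang \cite{SY} treated quadratic polynomials of high type. Dudko and Lyubich \cite{DL} proved a priori bounds for quadratic polynomials that are uniform in $\theta$, and Dudko, Luo and Zhang \cite{DLZ} obtained multicritical versions.

The simplest map violating the second hypothesis is $E(z)=e^z+\kappa$. Herman \cite{He} proved that a fixed Siegel disk of $E$ is unbounded when $\theta$ is Diophantine. Rempe \cite{Re2} proved that if $E$ has an unbounded Siegel disk, then $\kappa$ lies on the boundary of a disk of the cycle. Such a boundary cannot be a Jordan curve, even on the sphere. Baker and Dom\'inguez \cite[p.~439]{BD} asked whether $\infty$ can be accessible from an invariant disk, and Rempe \cite[Conjecture 7.3.2]{Re1} conjectured that it is for the golden mean. Recently Fu, Yang and Zhang \cite{FYZ} proved that $\kappa$ and $\infty$ are accessible from fixed disks of bounded type.

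\subsection{Purpose}

We prove accessibility with neither of the two hypotheses.

\medskip\noindent\textbf{Definition.} Let $\Omega\subset\bbC$ be a simply connected domain, $\Omega'\subset\Omega$ a domain containing $0$, and $v\in\Omega\setminus\{0\}$. A holomorphic map $f:\Omega'\to\Omega$ fixing $0$ is \textbf{simple}, with singular value $v$, if it is not injective and is a covering over $\Omega\setminus\{0,v\}$.
\medskip

We write $D_r=h(\{|z|\le r\})$ for the closed invariant disks.

\begin{theo}\label{thm_main}
There is a universal constant $C$ with the following property. Let $f$ be a simple map with a Siegel disk $\Delta\subset\Omega'$ centered at $0$, of any irrational rotation number. If $v\in\partial\Delta$, then there is $t\in\bbR$ such that
\[
 |h(re^{2\pi it})-v|\le C\,\dist(v,D_r)
\]
for all $r$ close enough to $1$. In particular, this internal ray lands at $v$.
\end{theo}

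\begin{theo}\label{thm_exp}
Suppose $E(z)=e^z+\kappa$ has an unbounded Siegel disk, of any period and any rotation number.
\begin{enumerate}
\item One disk of the cycle has an internal ray landing at $\kappa$.
\item In each disk of the cycle, the internal rays tend to $\infty$ for a dense set of angles.
\item On each disk of the cycle, the internal angle extends continuously to the boundary in $\bbC$, and semiconjugates the first return map to the rotation. Thus the boundary contains no periodic point, and is not the whole Julia set.
\end{enumerate}
\end{theo}

Theorem~\ref{thm_main} also applies to both classes of \cite{Ch}; see Section~\ref{sec_ex}.

Here is the idea. Seen from outside $D_r$, the map is a circle diffeomorphism. For each level $m$ of the continued fraction, we let $r$ grow until an arc of level $m$ carries nearly all the harmonic measure seen from $v$, and we stop there. Up to that moment there are real bounds whose constants do not depend on the singularity, because we never pull back across $v$. They give a disk $U_m$ that is almost invariant and almost reaches $v$. We then compare the Riemann maps of $U_m$ and $U_{m+1}$. A large partial quotient may let $\Delta$ grow long thin hairs. The comparison shows that the hair pointing at $v$ is never much behind the others.

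Several ingredients come from earlier work. Estimating the invariant curves inside $\Delta$ through circle maps is an idea of Shishikura and Zhang \cite{Zh}. External circle maps and almost invariant curves were used by P\'erez-Marco \cite{PM}. Proposition~\ref{prop_real} is a variant of the real bounds of \'Swi\c{a}tek and Herman, proved with the usual smallest interval argument and Poincar\'e neighborhoods \cite{Sw,dMvS}. The disks $U_m$ play the role of the pseudo-Siegel disks of \cite{DL}. The logarithmic change of heights between two levels is familiar from Yoccoz \cite{Yo} and from near-parabolic renormalization \cite{Che,SY}. Differences of Green functions at successive return times also appear in \cite{Ge}. The proof of Theorem~\ref{thm_main} quotes none of these results, and uses only classical function theory.

\section{The external circle map}

Until Section~\ref{sec_ray}, $f$ is as in Theorem~\ref{thm_main}. Let $p_m/q_m$ be the convergents of $\theta$, and $\delta_m=|q_m\theta-p_m|$. We use the following standard facts.
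\begin{itemize}
\item $\delta_m\ge2\delta_{m+2}$. Hence $\sum_{j\ge m}\delta_j\le4\delta_m$, and $\sum_{j\ge m}\sqrt{\delta_j}\le 7\sqrt{\delta_m}$.
\item In an orbit of the rotation on $\bbR/\bbZ$, any $q_{m+1}$ consecutive points are $\delta_m$-separated, and any $2q_{m+1}$ consecutive points leave no gap longer than $\delta_m$.
\end{itemize}
The symbols $c$, $C$, $\lesssim$, $\asymp$, $O(\cdot)$ and the word ``bounded'' refer to constants that do not depend on $f$, $\theta$, $m$ or $r$. They may depend on auxiliary parameters ($\tau$, $\lambda$, $\rho$, $R$), which will take finitely many universal values. We always assume $m$ large and $r$ close to $1$; how large and how close may depend on $f$.

\subsection{Construction}\label{sub_constr}

Let $\psi$ be the inverse of $f|_\Delta$. It can be continued along every path in $\Omega\setminus\{0,v\}$. Put $A_r=\Omega\setminus D_r$. Along a path in $A_r\setminus\{v\}$ starting from $\partial D_r$, the continuation takes its values in $A_r$, because $\Omega'\subset\Omega$ and $f(D_r)=D_r$.

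Join $\partial D_r$ to $v$ by an arc in $A_r$. Consider the loop that follows this arc, turns once around $v$ and comes back. \emph{This loop changes the branch $\psi$.} Indeed, together with $\partial D_r$ it generates the fundamental group of $\Omega\setminus\{0,v\}$, and $\partial D_r$ preserves the branch. If both did, the connected covering $f$ would have degree one.

Let $\Phi:\Sigma\to A_r$ be a universal covering with deck group $\bbZ$, where
\[\Sigma=\{0<\Im\zeta<H\},\qquad 0<H\le\infty.\]
We normalize it so that $\Phi(\nu)=v$ with $\nu=i\eps$. It extends analytically to $\bbR$, and there $\Phi(x)=h(re^{-2\pi it(x)})$ with $t$ increasing and $t(x+1)=t(x)+1$. We call $t(x)$ the \textbf{label} of $x$. The \textbf{angular length} of an interval is the length of its set of labels.

The map $\psi$ lifts to an analytic diffeomorphism $G$ of $\bbR$ with $t\circ G=t+\theta$. It can be continued along all paths in $\Sigma\setminus(\nu+\bbZ)$, with values in $\Sigma$.

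Since $\dist(v,D_r)\to0$ as $r\to1$, we have
\[\eps/\min(H,1)\longrightarrow0.\]
Indeed $\eps/H$ is the harmonic measure of $\partial\Omega$ in $A_r$ seen from $v$, and $\eps$ is the modulus of an annulus separating $D_r$ from $v$ and $\infty$.

Let $\omega$ denote harmonic measure in $\Sigma$. The \textbf{mass} of an interval $T\subset\bbR$ is $\mu(T)=\omega(\nu,T)$. We put $\mu^*(T)=\max_{j\in\bbZ}\mu(T+j)$.

\subsection{Real bounds}

For an open interval $T$ of length less than $1$, let
\[\Sigma_T=\{|\Im\zeta|<H\}\setminus(\bbR\setminus T).\]
A \emph{strip coordinate} for $T$ is a conformal map from $\Sigma_T$ to $\{|\Im|<1\}$ sending $T$ to $\bbR$ and $\Sigma$ to the upper half. On $\Sigma$ its imaginary part is $1-\omega(\cdot,T)$. The \emph{lens} $L(T,a)$ is the set $|\Im|<a$ in this coordinate; it is a hyperbolic neighborhood of $T$ in $\Sigma_T$. The \emph{relative length} of a subinterval of $T$ is its length in this coordinate.

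\begin{lemma}\label{lem_lens}
Let $b=1-\mu^*(T)$. For $a\le b$, the map $G$ extends to $L(T,a)$ and sends it into $L(G(T),a/b)$. It is univalent there if moreover $a\le1/2$. It multiplies relative lengths by at most $1/b$.
\end{lemma}

\begin{proof}
The upper half of $L(T,b)$ is simply connected and avoids $\nu+\bbZ$. So $G$ extends to it, and to the lower half by reflection. In strip coordinates, the maximum principle gives $|\Im G(\zeta)|\le|\Im\zeta|/b$. This proves the inclusion and the bound on the derivative along $T$.

If $G(\zeta)=G(\zeta')$ with $\zeta,\zeta'$ in the upper half, then applying $f\circ\Phi$ gives $\zeta-\zeta'\in\bbZ$. But $L(T,1/2)$ lies in $\{\Re\zeta\in T\}$, so $\zeta=\zeta'$.
\end{proof}

A \textbf{cell} of level $m$ is a closed interval of angular length $\delta_m$. Let $g_m=G^{q_m}-p_m$. The cell of $x$ is the interval between $x$ and $g_m(x)$, and its length is denoted by $\ell_m(x)$.

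We say that $(m,r)$ is \textbf{$\tau$-regular} if every interval of angular length $5\delta_m$ has mass at most $1-\tau$. Then $(j,r)$ is also $\tau$-regular for all $j\ge m$.

\begin{prop}[Real bounds]\label{prop_real}
Suppose $(m,r)$ is $\tau$-regular, and write $\ell=\ell_m$.
\begin{enumerate}
\item[(a)] Two intersecting cells of level $m$ have comparable lengths. Moreover $\ell\lesssim\min(H,1)$ and $|\ell'|\lesssim1$.
\item[(b)] For $x\in\bbR$ and $0\le k\le2q_{m+1}$, the map $G^k$ is univalent on the disk $B(x,c\ell(x))$, with $|(G^k)'|\asymp\ell(G^kx)/\ell(x)$. The upper half of this disk avoids $\nu+\bbZ$ and is mapped into $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T$ have angular length at most $5\delta_m$. The intervals $G^k(T)$, $0\le k<9q_{m+1}$, cover each point of $\bbR/\bbZ$ at most $54$ times. Hence $\sum_k\mu^*(G^kT)\le54$. Each term is at most $1-\tau$, so the product of the numbers $1-\mu^*(G^kT)$ is bounded below. Lemma~\ref{lem_lens} gives:

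\smallskip
$(*)$ \emph{For $k\le9q_{m+1}$, the map $G^k$ is univalent on a lens $L(T,c)$ that avoids $\nu+\bbZ$, and multiplies relative lengths by a bounded factor.}
\smallskip

One of the two cells with endpoint $0$ has length $\lesssim\eps$, since otherwise their union would have mass greater than $1-\tau$. So a shortest cell $I$ is shorter than $H$. Its two neighbors $g_m^{\pm1}(I)$ are at least as long as $I$. Therefore $I$ has bounded relative length in the union of the three cells. By $(*)$, the same is true of $I_k=G^k(I)$ for $k\le9q_{m+1}$.

The hyperbolic density of $\Sigma_T$ at $x\in T$ is $\gtrsim1/H$ and $\gtrsim1/\dist(x,\partial T)$. Thus $|I_k|\lesssim H$, and both neighbors of $I_k$ have length $\gtrsim|I_k|$. Since $g_m(I_k)=I_{k+q_m}-p_m$, it follows that for $3q_{m+1}\le k<5q_{m+1}$ the seven cells $g_m^i(I_k)$, $|i|\le3$, have comparable lengths. These $I_k$ cover $\bbR/\bbZ$.

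Now apply $(*)$ to the union of the five middle cells. The lens contains a neighborhood of radius $\asymp|I_k|$ of the three middle cells. By Koebe's theorem, all the maps $G^j$ with $j\le2q_{m+1}$, and in particular $g_m$, have bounded distortion on a slightly smaller neighborhood. So $g_m'\asymp1$ and $\ell\asymp|I_k|$ on these three cells. Both statements follow.
\end{proof}

\subsection{The next level is not negligible}

The following lemma is the only place where we use that $v$ is really singular.

\begin{lemma}\label{lem_next}
There are universal constants $\tau_0\in(0,1/6)$ and $\eta_0>0$ with the following property. If an interval of angular length $5\delta_m$ has mass at least $1-\tau_0$, then some cell of level $m+1$ has mass at least $\eta_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of examples, with $f$ allowed to vary, in which $\delta_m\to0$ and $\eps/\min(H,1)\to0$, an interval $J$ of angular length $5\delta_m$ has mass $1-o(1)$, and all cells of level $m+1$ have mass $o(1)$. We pass to subsequences freely. After rescaling by $1/\eps$, the strip $\Sigma$ tends to $\bbH$ and $\nu=i$. The map $g_{m+1}$ tends to the identity on compact subsets of $\bbR$. Write $q=q_{m+1}$.

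Let $T$ have the least possible angular length among the intervals of mass $1/6$. This length is at most $\delta_m$, and every interval of the same angular length has mass at most $1/6$. We may assume that $T$ converges to an interval, possibly a half-line. Choose a point $x_0$ inside the limit.

The open intervals $G^k(T)+j$, for $0\le k<q$ and $j\in\bbZ$, are pairwise disjoint. At most seven of them meet $J$, and these have distinct indices $k$, which we call \emph{heavy}. All the others have total mass $o(1)$. Cut the composition $G^q$ into at most fifteen blocks, each being one heavy step or a run of steps that are not heavy. Read each block in the strip coordinates for the intervals $G^k(T)$, normalized so that $G^k(x_0)$ goes to $0$.

By Lemma~\ref{lem_lens}, the blocks are defined on a fixed neighborhood of $0$, fix $0$, and form normal families. Their composition tends to the identity. So each limit is non-constant, and hence locally univalent.

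A run that is not heavy is defined on lenses $L(\cdot,1-o(1))$, so its limit is defined on the whole strip. For a heavy step, all the singular points but at most one are within $o(1)$ of the upper boundary of the strip. Its limit can therefore be continued along every path in the upper half of the strip that avoids one point. By Vitali's theorem, the continuations converge. In both cases, the limit is locally univalent and sends the open upper half of the strip into itself.

Take a short path from $x_0$ to a point $\zeta_0\in\bbH$. Take a second path, made of the first one followed by a simple loop around $\nu$. After a small perturbation, their successive images under the limit blocks avoid the exceptional points. Then, far enough in the sequence, $g_{m+1}$ can be continued along both paths. The two branches obtained near $\zeta_0$ both tend to the identity, so they take a common value, at points $\zeta$ and $\zeta'$ close to $\zeta_0$. Applying $f^q\circ\Phi$ to this value gives $\zeta=\zeta'$. Applying $f^{q-1}\circ\Phi$ then shows that the loop does not change the branch $\psi$. This contradicts Section~\ref{sub_constr}.
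\end{proof}

From now on, \emph{regular} means $\tau_0$-regular.

\section{Almost invariant disks}

Let $(m,r)$ be regular, and write $\delta=\delta_m$. For small $\lambda>0$, put
\[
 P^\lambda(t)=\Phi\bigl(x+i\lambda\ell_m(x)\bigr),\qquad\text{where }t=t(x).
\]
Let $U^\lambda=U^\lambda(m,r)$ be the Jordan domain bounded by the curve $P^\lambda$. It is $D_r$ together with a collar. Put
\[X_m=\psi^{q_m}-\mathrm{id}.\]
For $z=\Phi(\zeta)$, put $\sigma(z)=\Im\zeta\cdot|\Phi'(\zeta)|$.

By Proposition~\ref{prop_real} and Koebe's theorem, for $k\le2q_{m+1}$,
\[G^k(x+i\lambda\ell_m(x))=G^k(x)+i\lambda\ell_m(x)(G^k)'(x)\,(1+O(\lambda)).\]
Thus there are universal constants $K\ge4$ and $\lambda_0>0$ such that $U^{K\lambda_0}$ is defined and the following four properties hold for $\lambda\le\lambda_0$.

\begin{enumerate}
\item[(C1)] We have $v\notin U^\lambda$. For $0\le k\le2q_{m+1}$, the map $\psi^k$ extends from $D_r$ to a univalent branch of $f^{-k}$ near $\overline{U^\lambda}$. It maps $U^\lambda$ into $U^{K\lambda/2}$. It sends $P^\lambda(t)$ to a point $P^{\lambda'}(t')$ with $\lambda/K\le\lambda'\le K\lambda/2$ and $t'=t+k\theta+O(\delta)$.
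\item[(C2)] The function $X_m$ vanishes only at $0$. At $z=P^\lambda(t)$ we have
\[|X_{m+1}(z)|\lesssim|X_m(z)|\asymp\sigma(z)\lesssim\dist(z,D_r).\]
\item[(C3)] The hyperbolic distance in $A_r$ between $z=P^\lambda(t)$ and $\psi^{q_m}(z)$ is bounded for fixed $\lambda$, and tends to infinity, uniformly, as $\lambda\to0$.
\item[(C4)] For fixed $0\le\lambda'<\lambda''\le K\lambda_0$, the annulus between the curves $P^{\lambda'}$ and $P^{\lambda''}$ has modulus $\asymp\delta$.
\end{enumerate}

For (C2) and (C3), note that if $\zeta=x+i\lambda\ell_m(x)$, then $g_m(\zeta)-\zeta=\pm\ell_m(x)(1+O(\lambda))$. This number is at distance $\asymp\ell_m(x)$ from $\bbZ$. Also $\Im g_m(\zeta)\asymp\Im\zeta$, and the same holds for $g_{m+1}$, which moves $\zeta$ by $O(\ell_m(x))$. Then apply Koebe's theorem to $\Phi$, which is injective on vertical strips of width $1$.

For (C4), the map $(x,y)\mapsto(\int_0^x d\xi/\ell_m(\xi),\,y/\ell_m(x))$ has bounded dilatation on the collar. It sends the collar to a flat cylinder of circumference $\asymp1/\delta$. Our moduli are normalized as height over circumference.

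\medskip
A \textbf{disk of level $m$} is a domain $U=U^\lambda(m,r)$ with $(m,r)$ regular and $\lambda\le\lambda_0$ fixed. We put $U^\circ=U^{\lambda/2}$ and $P_U=P^{\lambda/2}$. Let $\chi:U\to\bbD$ be a Riemann map fixing $0$, and let
\[
 W_U=\frac1{2\pi i}\log\chi,\qquad u_U=\Im W_U .
\]
The coordinate $W_U$ takes values in $\bbH/\bbZ$. We call $u_U$ the \textbf{height}. Let $\Psi_k$ be $\psi^k$ read in this coordinate, lifted so that $\Psi_k(w)=w-k\theta+o(1)$ as $\Im w\to\infty$.

\begin{prop}\label{prop_disk}
Let $U=U^\lambda$ be a disk of level $m$.
\begin{enumerate}
\item[(a)] For fixed $\rho\in(0,1)$, we have $u_U\asymp\delta$ on $\partial U^{\rho\lambda}$. In particular $u_U\gtrsim\delta$ on $U^\circ$.
\item[(b)] On $U^\circ$ we have $|X_mW_U'|\asymp\delta$.
\item[(c)] There is $C_0$ such that $\{u_U\ge C_0\delta\}\subset U^\circ$ and, for $\Im w\ge C_0\delta$, $0\le k\le2q_{m+1}$ and $p\in\bbZ$, the point $\Psi_k(w)$ is defined and
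\[
 |\Im\Psi_k(w)-\Im w|\lesssim\delta,\qquad|\Psi_k(w)+p-w|\lesssim\delta+|k\theta-p|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) Write $u_\lambda$ for the height in $U^\lambda$. For $\lambda'<\lambda$, the modulus of $U^\lambda\setminus\overline{U^{\lambda'}}$ lies between the minimum and the maximum of $u_\lambda$ on $\partial U^{\lambda'}$. By Schwarz's lemma, $u_{K\lambda}\circ\psi^k\ge u_\lambda$. By (C1), any point of $\partial U^{\lambda/2}$ is sent by some $\psi^k$ within bounded hyperbolic distance, in the collar of $U^{K\lambda}$, of any other. Harnack's inequality and (C4) give
\[
 \max_{\partial U^{\lambda/2}}u_\lambda\lesssim\min_{\partial U^{\lambda/2}}u_{K\lambda}\lesssim\delta .
\]
The same argument, with $\lambda/K$ in place of $\lambda$, gives
\[
 \delta\lesssim\max_{\partial U^{\lambda/2K}}u_{\lambda/K}\lesssim\min_{\partial U^{\lambda/2K}}u_\lambda .
\]
Harnack's inequality extends both bounds to each curve $\partial U^{\rho\lambda}$.

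(b) The function $X_mW_U'$ is holomorphic and has no zero in $U$, the origin included. On $\partial U^\circ$ we have $|X_m|\asymp\sigma\asymp\dist(\cdot,\partial U)\asymp u_U/|W_U'|$. Apply (a), and the maximum principle to the function and to its reciprocal.

(c) By (a), the set $\{u_U\ge C_0\delta\}$ lies in $U^{\lambda/K}$ when $C_0$ is large. The function $W_U\circ\psi^k-W_U+p$ is holomorphic on $U^{\lambda/K}$. On the boundary, its imaginary part is $O(\delta)$ by (a) and (C1). Its value at a boundary point $\Phi(\zeta)$ is the increment of $W_U\circ\Phi$ along a path in the collar from $\zeta$ to $G^k(\zeta)-p$. Such a path passes over $O(1+|k\theta-p|/\delta)$ cells. Over each cell it can be taken of bounded hyperbolic length in $U$ and at height $\asymp\delta$, so that it contributes $O(\delta)$. The maximum principle concludes.
\end{proof}

We will need closed curves made from an orbit. Let $z$ have a large height compared with $C_0\delta$, and let $w=W_U(z)$. Let $\alpha$ and $\beta$ be paths in $\{u_U\ge C_0\delta\}\setminus\{0\}$ that go, in the coordinate $W_U$, from $w$ to $\Psi_{q_m}(w)+p_m$ and to $\Psi_{q_{m+1}}(w)+p_{m+1}$ respectively. Then
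\begin{equation}\label{eq_cycle}
 \sum_{0\le k<q_{m+1}}\psi^k(\alpha)\ -\sum_{0\le k<q_m}\psi^k(\beta)
\end{equation}
is a cycle, because the endpoints cancel. Its winding number around $0$ is $q_{m+1}p_m-q_mp_{m+1}=\pm1$.

\section{From one disk to another}

In this section $U$ is a disk of level $m$, and $V\subset U^\circ$ is a disk of level $j\ge m$. They may correspond to different values of $r$. The function
\[\varphi=u_U-u_V\]
is harmonic and non-negative on $V$. The change of coordinates $Q=W_U\circ W_V^{-1}$ lifts to a univalent map from $\bbH$ to $\bbH$. Fix $c_0$ such that $u_V\ge c_0\delta_j$ on $V^\circ$.

\begin{prop}\label{prop_upper}
For $\Im w\ge c_0\delta_j$ we have
\[|Q'(w)-1|\lesssim\delta_m/\Im w.\]
If $j=m$, then $|\varphi-\varphi(0)|\lesssim\delta_m$ on $V^\circ$.
\end{prop}

\begin{proof}
Write $\delta=\delta_m$, and take $C_0$ valid for both disks. By Proposition~\ref{prop_disk}(c), $\varphi\circ\psi^k-\varphi=O(\delta)$ for $k\le2q_{m+1}$, wherever $u_U\ge C_0\delta$ and $u_V\ge C_0\delta_j$. If the paths $\alpha,\beta$ issued from $z$ lie in this region, the maximum principle for the cycle \eqref{eq_cycle} gives
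\begin{equation}\label{eq_av}
 |\varphi(z)-\varphi(0)|\lesssim\delta+\operatorname{osc}_{\alpha\cup\beta}\varphi .
\end{equation}
The paths may be chosen straight in either coordinate, since $W_U-W_V$ is single valued on $V$. In both cases they have length $O(\delta)$ in that coordinate.

Fix a large constant $C_1$. Let $2C_0\delta_j\le\Im w\le2C_1\delta$, and write $|Q'(w)|\Im w=R\delta$. We claim that $R$ is bounded. By Koebe's theorem, $Q(B(w,\frac12\Im w))$ contains the disk of center $Q(w)$ and radius $R\delta/8$. On this disk $u_V$ varies by $O(\delta)$. If $R$ is large, we may apply \eqref{eq_av} at the two points $Q(w)$ and $Q(w)+iR\delta/16$, with paths that are straight for $W_U$. So $\varphi$ takes the value $\varphi(0)+O(\delta)$ at both. But the two values differ by $R\delta/16+O(\delta)$. This proves the claim. By Koebe's distortion theorem, we get
\begin{equation}\label{eq_Q}
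 |Q'(w)|\lesssim\delta/\Im w\qquad\text{for }c_0\delta_j\le\Im w\le2C_1\delta .
\end{equation}

Next apply \eqref{eq_av} at the points where $u_V=C_1\delta$, with paths that are straight for $W_V$. The oscillation is $O(\delta)$ by \eqref{eq_Q}. Hence $\varphi-\varphi(0)=O(\delta)$ on $\{u_V=C_1\delta\}$, and so on $\{u_V\ge C_1\delta\}$. Since $\varphi=\Im(Q(w)-w)$, the gradient estimate for harmonic functions gives $|Q'(w)-1|\lesssim\delta/\Im w$ for $\Im w\ge2C_1\delta$. With \eqref{eq_Q}, this proves the first statement. If $j=m$, integrating it from height $C_1\delta$ down to height $c_0\delta$ gives the second.
\end{proof}

This proposition bounds how deep $V$ can lie inside $U$. The next one is a bound of the same order in the other direction, at \emph{every} point of $V$.

\begin{prop}\label{prop_lower}
Suppose $j=m+1$, and that there is $b\in V^\circ$ with $u_U(b)\lesssim\delta_m$ and $|X_{m+1}(b)|\gtrsim|X_m(b)|$. Then, on $V$,
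\[
 \varphi\ \ge\ c\,\delta_m\log^+\frac{\min(u_V,\delta_m)}{\delta_{m+1}}-C\delta_m .
\]
\end{prop}

\begin{proof}
Write $\delta=\delta_m$ and $\delta'=\delta_{m+1}$, and fix a large constant $C_1$. Since $\varphi\ge0$ and $\varphi$ is harmonic, it is enough to treat a point $z$ whose height $Y=u_V(z)$ lies in $[C_1\delta',\delta]$.

The function $\xi=X_{m+1}/X_m$ is holomorphic on $U$, and bounded by (C2). On $V^\circ$, Proposition~\ref{prop_disk}(b) for both disks gives $|\xi|\asymp(\delta'/\delta)|Q'\circ W_V|$. By \eqref{eq_Q} and the maximum principle,
\[
 |\xi|\lesssim\delta'/Y\qquad\text{on the connected set }Z=\{u_V\ge Y/2\}.
\]

Let $y=\max(u_U(z),C_1\delta)$. The connected set $\{u_V\ge Y\}$ contains $z$ and $0$, so it contains a point $z'$ with $u_U(z')=y$. By Proposition~\ref{prop_disk}(c), the points $\psi^k(z')$, $k\le2q_{m+1}$, belong to $Z$ and have height $y+O(\delta)$ in $U$. They include the vertices of a cycle \eqref{eq_cycle} whose edges have length $O(\delta)$ for $W_U$; indeed $\Psi_k'$ is bounded at this height, by the first estimate in (c). The cycle winds around $0$. So at one of these points, $\Re W_U$ is within $O(\delta)$ of $\Re W_U(b)$ modulo $1$.

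In the coordinate $W_U$, the set $Z$ therefore contains a path to $i\infty$ that starts at height $\asymp y$ and at distance $O(y)$ from $b$. The point $b$ has height $\asymp\delta$. By the inequalities of Beurling and Harnack, the harmonic measure of $Z$ in $U$ seen from $b$ is $\gtrsim\delta/y$. The two constants theorem gives
\[
 1\lesssim|\xi(b)|\lesssim(\delta'/Y)^{c\delta/y}.
\]
Thus $y\gtrsim\delta\log(Y/\delta')$. Finally $\varphi(z)=u_U(z)-Y\ge y-C_1\delta-\delta$.
\end{proof}

\section{Following the singular value}

\subsection{Stopping times}

Fix $r_0$ close to $1$. The largest mass of an interval of angular length $5\delta_m$ depends continuously on $r$. It tends to $0$ as $m\to\infty$, uniformly on compact subsets of $[r_0,1)$. Let $s_m$ be the first $r\ge r_0$ at which it equals $1-\tau_0$.

This time exists. Otherwise, by (C1) and (C4), for all $r\geq r_0$ an annulus of modulus $\gtrsim\delta_m$ would separate $D_r$ from $v$ and $\infty$, whereas $v\in\partial\Delta$. The sequence $s_m$ is non-decreasing and tends to $1$. The pairs $(j,s_m)$ with $j\ge m$ are regular. We define
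\[
 U_m=U^{\lambda_0}(m,s_m),\qquad \widehat U_m=U^{\lambda_0/K}(m,s_m),\qquad V_m=U^{\lambda_1}(m+1,s_m),
\]
where $\lambda_1$ is given by the next lemma. The disk $V_m$ has the same $r$ as $U_m$ and the same level as $U_{m+1}$.

\begin{lemma}\label{lem_incl}
For a small universal $\lambda_1$, we have
\[V_m\subset U_m^\circ\qquad\text{and}\qquad U^{K\lambda_1}(m+1,s_m)\subset\widehat U_{m+1}^\circ.\]
\end{lemma}

\begin{proof}
The first inclusion holds because $\ell_{m+1}\lesssim\ell_m$. If the second fails, follow a path in the collar of $U^{K\lambda_1}(m+1,s_m)$ from $D_{s_m}$ to its first point $z$ on $\partial\widehat U_{m+1}^\circ$. Along this path, the branches of $\psi^{q_{m+1}}$ given by the two disks agree. By (C3), the distance from $z$ to $\psi^{q_{m+1}}(z)$ is bounded in $A_{s_{m+1}}$, hence in the larger domain $A_{s_m}$. For $\lambda_1$ small, this contradicts (C3) for $(m+1,s_m)$.
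\end{proof}

For a regular pair $(j,r)$, say that a label $t\in\bbR/\bbZ$ is \textbf{$R$-close} if $P^{\lambda_0/2}(t)$ is within hyperbolic distance $R$ of $v$ in $A_r$. Up to a change of constants, this is equivalent to each of the following conditions on some cell of level $j$ that contains a point with label $t$ modulo $1$:
\begin{enumerate}
\item[(i)] it has length $\asymp\eps$ and lies at distance $O(\eps)$ from $0$;
\item[(ii)] it has mass $\gtrsim1$.
\end{enumerate}
Only the implication from (ii) to (i) needs a comment. A cell as in (ii) has length $\gtrsim\eps$ and lies at distance $O(\eps)$ from $0$. If it were much longer than $\eps$, then by Proposition~\ref{prop_real}(a) its union with its two neighbors would have mass greater than $1-\tau_0$.

By the definition of $s_m$, and by Lemma~\ref{lem_next}, each of the pairs $(m,s_m)$ and $(m+1,s_m)$ has an $R_0$-close label, with $R_0$ universal.

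\begin{lemma}\label{lem_height}
Let $U$ be $U_{m+1}$ or $\widehat U_{m+1}$. Then $0\le u_U-u_{V_m}\lesssim\delta_{m+1}$ on $V_m^\circ$. Moreover, $D_{s_m}$ contains a point where $u_U\lesssim\delta_{m+1}$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_{m+1}$. Let $z=P_{V_m}(t)$, where $t$ is $R_0$-close for $(m+1,s_m)$. By (C2) and Proposition~\ref{prop_disk}(b),
\[|z-v|\lesssim\sigma(z)\asymp|X_{m+1}(z)|\asymp\delta/|W_U'(z)|.\]
By Koebe's theorem, $U$ contains the disk of center $z$ and radius $c\min(u_U(z),1)/|W_U'(z)|$. Since $v\notin U$, we get $u_U(z)\lesssim\delta$. The first statement now follows from Proposition~\ref{prop_upper}.

In particular $u_U\lesssim\delta$ on $\partial V_m^\circ$, so $V_m^\circ$ contains $\{u_U>C\delta\}$. The annulus $V_m^\circ\setminus D_{s_m}$ has modulus $\lesssim\delta$ by (C4). So $D_{s_m}$ cannot lie in $\{u_U>C'\delta\}$ when $C'$ is large.
\end{proof}

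\subsection{Base points}

Labels at two different times $s_m$ and $s_{m+1}$ need not correspond to nearby points, because we do not know yet that internal rays do not spiral. They do correspond after a rotation.

\begin{lemma}\label{lem_parent}
There is $\gamma_m\in\bbR/\bbZ$ such that, for all $t$, the points $P_{U_{m+1}}(t)$ and $P_{V_m}(t+\gamma_m)$ are at bounded hyperbolic distance in $U_{m+1}\setminus D_{s_m}$.
\end{lemma}

\begin{proof}
Write $\widehat U=\widehat U_{m+1}$, $V=V_m$, $D=D_{s_m}$ and $\delta=\delta_{m+1}$. Follow the geodesic of $\widehat U$ from $P_{\widehat U}(0)$ toward the origin, until it first meets $\partial V^\circ$, at a point $P_V(\gamma_m)$. By Lemma~\ref{lem_height}, both endpoints have height $\asymp\delta$ in $\widehat U$. So this path has bounded hyperbolic length in $\widehat U$.

At every point $z\in\partial V^\circ$ we have
\[
 \dist(z,\partial\widehat U)\asymp\delta/|W_{\widehat U}'(z)|\asymp|X_{m+1}(z)|\lesssim\dist(z,D).
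\]
So $\partial V^\circ$ stays at a definite hyperbolic distance from $D$ in $\widehat U$. The same is then true of our path, which is outside $V^\circ$. Hence its length is also bounded in $\widehat U\setminus D$.

For $k\le2q_{m+2}$, the map $\psi^k$ sends $\widehat U\setminus D$ into $U_{m+1}\setminus D$, so it does not increase hyperbolic lengths. By (C1) and Lemma~\ref{lem_incl}, the endpoints of the image path are at bounded distance, in $U_{m+1}\setminus D$, from $P_{U_{m+1}}(k\theta)$ and $P_V(k\theta+\gamma_m)$. Finally, every $t$ is within $\delta$ of one of these $k\theta$.
\end{proof}

Since $A_{s_{m+1}}\subset A_{s_m}$, Lemma~\ref{lem_parent} and criterion (ii) give:
\begin{equation}\label{eq_down}
\begin{gathered}
 \text{if $t$ is $R$-close for $(m+1,s_{m+1})$, then $t+\gamma_m$ is $R'$-close}\\
 \text{for both $(m+1,s_m)$ and $(m,s_m)$, where $R'$ depends only on $R$.}
\end{gathered}
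\end{equation}
The constant gets worse at each step. The next lemma will repair this.

\begin{lemma}\label{lem_conc}
For each $R$ there is an integer $L$ such that any two labels that are $R$-close for $(m,s_m)$ are within $7\delta_{m-L}$ of each other.
\end{lemma}

\begin{proof}
The two labels give two cells of mass at least $2\tau$, where $\tau=\tau(R)>0$. It is enough to show that $(m-L,s_m)$ is not $\tau$-regular. For then an interval of angular length $5\delta_{m-L}$ has mass greater than $1-\tau$, and it must meet both cells.

Suppose that this pair is $\tau$-regular. Let $x=O(\eps)$ be a point of the first cell. For $j\le m$, consider the two cells of level $j$ with endpoint $x$. For $j=m$ they have length $\asymp\eps$. Since $\delta_j\ge2\delta_{j+2}$, each of them contains the corresponding cell of level $j+2$ and its neighbor. By Proposition~\ref{prop_real}(a), for $m-L\le j\le m-2$ it is therefore longer than the cell of level $j+2$ by a factor at least $1+c(\tau)$. If $L$ is large, the union of the two cells of level $m-L$ then has mass greater than $1-\tau$, a contradiction.
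\end{proof}

\begin{prop}[Base points]\label{prop_base}
There are points $b_m\in\partial V_m^\circ$ with the following properties.
\begin{enumerate}
\item[(a)] $|b_m-v|\lesssim\dist(v,D_{s_m})$.
\item[(b)] $u_{U_m}(b_m)\asymp\delta_m$ and $|X_{m+1}(b_m)|\asymp|X_m(b_m)|$.
\item[(c)] The points $b_m$ and $b_{m+1}$ are at bounded hyperbolic distance in $U_{m+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e_m$ be $R_0$-close for $(m,s_m)$. By \eqref{eq_down} and Lemma~\ref{lem_conc}, there is a universal $L$ such that $|e_{m+1}+\gamma_m-e_m|\le7\delta_{m-L}$ in $\bbR/\bbZ$. Therefore
\[
 t_m=\lim_{j\to\infty}\,(e_j+\gamma_{j-1}+\dots+\gamma_m)
\]
exists. It satisfies $t_m=t_{m+1}+\gamma_m$ and $|t_m-e_m|\le28\delta_{m-L}$.

Apply the last inequality at the index $m+L$. It shows that $t_m$ is within $28\delta_m$ of $e_{m+L}+\gamma_{m+L-1}+\dots+\gamma_m$. By $L$ applications of \eqref{eq_down}, the latter label is $R_1$-close for $(m,s_m)$, with $R_1$ universal. By Proposition~\ref{prop_real}(a), $t_m$ is then $R_2$-close for $(m,s_m)$, with $R_2$ universal. Since this also holds for $t_{m+1}$, one more application of \eqref{eq_down} shows that $t_m$ is $R_3$-close for $(m+1,s_m)$.

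Thus, at time $s_m$ and at the label $t_m$, we have $\ell_{m+1}\asymp\ell_m\asymp\eps$. Put $b_m=P_{V_m}(t_m)$. It is at bounded distance from $v$ in $A_{s_m}$, which gives (a) by Koebe's theorem. It is also at bounded distance from $P_{U_m}(t_m)$ in the collar of $U_m$. This gives (b), by Proposition~\ref{prop_disk}(a) and by (C2) at both levels. Finally, $b_m$ and $b_{m+1}$ are both at bounded distance from $P_{U_{m+1}}(t_{m+1})$ in $U_{m+1}$, the first one by Lemma~\ref{lem_parent}.
\end{proof}

\section{The ray}\label{sec_ray}

Write $W_m=W_{U_m}$ and $u_m=\Im W_m$, with the normalization $\Re W_m(b_m)=0$. Thus $|W_m|$ measures the distance to the base point, and $u_m$ the distance to the boundary.

\begin{lemma}\label{lem_rec}
Let $z\in D_{s_m}\setminus\{0\}$. To each determination of $W_{m+1}(z)$ there corresponds one of $W_m(z)$ such that
\begin{equation}\label{eq_up}
 |W_m(z)|\le|W_{m+1}(z)|+C\delta_m\Bigl(1+\log^+\frac{|W_{m+1}(z)|}{\delta_{m+1}}\Bigr).
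\end{equation}
Moreover,
\begin{equation}\label{eq_low}
 u_m(z)\ge u_{m+1}(z)+c\,\delta_m\log^+\frac{\min(u_{m+1}(z),\delta_m)}{\delta_{m+1}}-C\delta_m .
\end{equation}
\end{lemma}

\begin{proof}
Let $W=W_{V_m}$, with $\Re W(b_m)=0$. Then $\Im W(b_m)\asymp\delta_{m+1}$. By Proposition~\ref{prop_base}, we may choose the lifts of the two changes of coordinates so that $W_m(b_m)=O(\delta_m)$ and $W_{m+1}(b_m)=O(\delta_{m+1})$.

The hyperbolic geodesic of $\bbH$ from $W(b_m)$ to $W(z)$ stays in $\{\Im w\ge c_0\delta_{m+1}\}$. Its length is $O(d)$, where $d=1+\log^+(|W(z)|/\delta_{m+1})$. Integrate Proposition~\ref{prop_upper} along it, for the inclusions $V_m\subset U_m^\circ$ and $V_m\subset U_{m+1}^\circ$. We get
\[
 |W_m(z)-W(z)|\lesssim\delta_m d,\qquad|W_{m+1}(z)-W(z)|\lesssim\delta_{m+1}d .
\]
The second inequality implies $|W(z)|\lesssim|W_{m+1}(z)|+\delta_{m+1}$, and \eqref{eq_up} follows.

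By Lemma~\ref{lem_height}, $u_{V_m}(z)\ge u_{m+1}(z)-C\delta_{m+1}$. Since $u_{V_m}(z)\gtrsim\delta_{m+1}$, we also have $u_{V_m}(z)\gtrsim u_{m+1}(z)$. Now \eqref{eq_low} follows from Proposition~\ref{prop_lower} for $V_m\subset U_m^\circ$, with $b=b_m$. That $b_m$ lies on $\partial V_m^\circ$ makes no difference in its proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
\emph{Choice of the angle.} The maps $\exp(2\pi iW_m)\circ h$ are defined on $\{|z|<s_m\}$, fix $0$, and take values in $\bbD$. Their derivatives at $0$ are bounded away from $0$, since $v\notin U_m$. Along a subsequence, they converge to a map $\chi:\bbD\to\bbD$ with $\chi'(0)\ne0$. By Proposition~\ref{prop_disk}(c) with $k=1$, the function $|\chi|$ is invariant under the irrational rotation. So $\chi(z)=az$ for some $a\neq0$. Choose $t$ with $ae^{2\pi it}>0$.

\smallskip
\emph{A comparison point.} Let $r$ be close to $1$, and define $n$ by $s_{n-1}<r\le s_n$. Put $z=h(re^{2\pi it})$. By Lemma~\ref{lem_height} and the minimum principle, there is $z'\in\partial D_r$ with $u_n(z')\lesssim\delta_n$. Let $M>n$ be a large index in the subsequence. By the choice of $t$, some determination of $W_M(z)$ satisfies $|W_M(z)|\le2u_M(z')$. Lemma~\ref{lem_rec} then provides determinations of $W_j(z)$ for $n\le j\le M$. Put
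\[
 x_j=|W_j(z)|,\qquad y_j=u_j(z').
\]
We have $y_j\gtrsim\delta_j$. By \eqref{eq_low}, for $j\ge m$,
\begin{equation}\label{eq_y}
 y_j\le y_m+4C\delta_m\lesssim y_m .
\end{equation}

\smallskip
\emph{Descent.} We claim that $x_m\le\Lambda y_m$ for $n\le m\le M$, with a universal $\Lambda\ge2$. This holds for $m=M$. Suppose it holds for all indices greater than $m$. Then, for $m\le j<M$,
\[
 \log^+\frac{x_{j+1}}{\delta_{j+1}}\le\log\Lambda+\log^+\frac{\min(y_{j+1},\delta_j)}{\delta_{j+1}}+\log^+\frac{y_{j+1}}{\delta_j}.
\]
Only the middle term depends on the partial quotient, and it is the term that appears in \eqref{eq_low}. Let $B=\max(2,C/c)$, with the constants of Lemma~\ref{lem_rec}. Subtract $B$ times \eqref{eq_low} at $z'$ from \eqref{eq_up} at $z$. We get
\[
 x_j-By_j\le x_{j+1}-By_{j+1}+C'\delta_j\Bigl(1+\log\Lambda+\log^+\frac{y_{j+1}}{\delta_j}\Bigr).
\]
By \eqref{eq_y}, $\delta_j\log^+(y_{j+1}/\delta_j)\lesssim\sqrt{\delta_jy_m}$. We also have $\sum_{j\ge m}\delta_j\lesssim y_m$ and $\sum_{j\ge m}\sqrt{\delta_j}\lesssim\sqrt{y_m}$. Summing from $m$ to $M-1$, and using $x_M\le By_M$, we obtain
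\[
 x_m\le C''(1+\log\Lambda)\,y_m ,
\]
where $C''$ does not depend on $\Lambda$. This is at most $\Lambda y_m$ if $\Lambda$ was chosen large enough. The claim is proved.

\smallskip
\emph{Conclusion.} For $m=n$, the claim gives $|W_n(z)|\lesssim\delta_n$. Since $u_n(z)\gtrsim\delta_n$, the points $z$ and $b_n$ are at bounded hyperbolic distance in $U_n$. By Koebe's theorem,
\[|z-b_n|\lesssim\dist(b_n,\partial U_n)\le|b_n-v|.\]
By Proposition~\ref{prop_base}(a),
\[
 |z-v|\lesssim|b_n-v|\lesssim\dist(v,D_{s_n})\le\dist(v,D_r).\qedhere
\]
\end{proof}

\section{Examples}\label{sec_ex}

\subsection{Exponential maps}

We use three known results on $E(z)=e^z+\kappa$.
\begin{itemize}
\item If $E$ has an unbounded Siegel disk, then $\kappa$ is on the boundary of a disk of its cycle \cite{Re2}.
\item If the orbit of $\kappa$ does not tend to $\infty$, then all periodic dynamic rays land \cite[Theorem 1]{Re3}.
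\item If all periodic rays land, then any two periodic Fatou components are separated by a pair of periodic rays with a common landing point \cite[Corollary D]{BF}.
\end{itemize}
The last two are needed only for periods greater than $1$.

\begin{proof}[Proof of Theorem~\ref{thm_exp}]
Let $p$ be the period, $F=E^p$, and $\Delta$ a disk of the cycle with $\kappa\in\partial\Delta$. We first find a simple restriction of $F$. If $p=1$, take $\Omega=\Omega'=\bbC$.

Suppose $p>1$. The orbit of $\kappa$ does not tend to $\infty$, since its closure contains $\partial\Delta$. Choose periodic ray pairs separating $\Delta$ from each of the other disks of the cycle. Let $\Gamma$ be the union of these finitely many pairs and of their forward images, landing points included. Let $\Omega$ be the component of $\bbC\setminus\Gamma$ containing $\Delta$. It is simply connected, because $\Gamma\cup\{\infty\}$ is a continuum. Let $\Omega'$ be the component of $F^{-1}(\Omega)$ containing $\Delta$. Since $F(\Gamma)\subset\Gamma$, we have $\Omega'\subset\Omega$.

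The point $\kappa$ is neither escaping nor periodic, so $\kappa\notin\Gamma$, and hence $\kappa\in\Omega$. The other singular values of $F$ are the $E^j(\kappa)$ with $0<j<p$. They lie in the closures of the other disks, which are disjoint from $\Omega$. So $F:\Omega'\to\Omega\setminus\{\kappa\}$ is a covering. It is not injective, since otherwise $E^{p-1}\circ F^{-1}$ would be a branch of $\log(w-\kappa)$ on a punctured neighborhood of $\kappa$.

In both cases, after a translation, $F:\Omega'\to\Omega$ is simple with singular value $\kappa$. Theorem~\ref{thm_main} gives (1).

The preimage of the ray in the previous disk of the cycle is an internal ray along which $\Re z\to-\infty$. All further preimages in the cycle tend to $\infty$ too, since $E$ maps bounded sets to bounded sets. In each disk their angles form an orbit of an irrational rotation. This proves (2).

The passage from (2) to (3) is known \cite{BD,JF}; we recall it. Take finitely many internal rays of a disk that tend to $\infty$. Their union is closed in $\bbC$ and contained in the disk. It cuts the plane into regions, each of which meets the disk in one angular sector. A boundary point has a neighborhood contained in one region. By (2), the sectors can be made arbitrarily narrow. So the internal angle has a limit at each boundary point, and the extension is continuous. It semiconjugates $F$ to an irrational rotation, which excludes periodic points. The Julia set, on the other hand, contains periodic points.
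\end{proof}

For a fixed disk, $\Re h(z)=\log|h(e^{2\pi i\theta}z)-\kappa|$, where $h$ parameterizes the disk. Theorem~\ref{thm_main} then says that along one internal ray, $\Re h$ is within a universal additive constant of its minimum on the circle $|z|=r$, for all $r$ close to $1$.

\subsection{Entire maps with two singular values}

Let $f$ be a non-linear entire map, fixing $0$, with singular values in $\{0,1\}$. It is simple, with $\Omega=\Omega'=\bbC$ and $v=1$. Let $U$ be the component of $f^{-1}(\bbD)$ containing $0$. As observed in \cite[\S3.2]{Ch}, the lift from $0$ of a Jordan arc joining $0$ to $1$ tends to $\infty$ if $U$ is unbounded. Otherwise it tends to a point independent of the arc, called the main critical point. Applying this to the ray of Theorem~\ref{thm_main}, we get:

\begin{cor}
Suppose $f$ has a Siegel disk $\Delta$ at $0$, of any rotation number, with $1\in\partial\Delta$. Then an internal ray lands at $1$. Its preimage in $\Delta$ lands at the main critical point if $U$ is bounded, and tends to $\infty$ if not. In the latter case, statements (2) and (3) of Theorem~\ref{thm_exp} hold for $\Delta$.
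\end{cor}

\subsection{Lavaurs maps}

Consider a horn map of $e^{2\pi ip/q}z+z^2$, in the coordinate $e^{2\pi iw}$ on the cylinder, so that the upper end becomes $0$. Restrict it to the component $\Omega'$ of its domain that contains $0$. It is a ramified covering over $\bbC^*$ with exactly one critical value \cite[\S3.3]{Ch}. So it is simple, with $\Omega=\bbC$.

\begin{cor}
If the horn map has a Siegel disk at the upper end, with the critical value on its boundary, then an internal ray lands at this value. The constant in the estimate of Theorem~\ref{thm_main} depends neither on $p/q$ nor on the rotation number.
\end{cor}

\section{Conclusion}

Theorem~\ref{thm_main} controls one ray, and gives no model of the whole boundary. For an unbounded exponential Siegel disk, the boundary fibers over the circle by Theorem~\ref{thm_exp}, and the topology of the fibers remains to be described.

Our proof needs the \emph{same} singular value to stop the disk at every level. With two free asymptotic values, they might take turns. We do not know whether $\infty$ is accessible from every unbounded Siegel disk of an entire map with finitely many singular values.

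\begin{thebibliography}{dMvS}

\bibitem[BD]{BD} I.~N. Baker and P.~Dom\'inguez, \emph{Boundaries of unbounded Fatou components of entire functions}, Ann. Acad. Sci. Fenn. Math. 24 (1999), 437--464.

\bibitem[BF]{BF} A.~M. Benini and N.~Fagella, \emph{A separation theorem for entire transcendental maps}, Proc. London Math. Soc. 110 (2015); arXiv:1112.0531.

\bibitem[Che]{Che} D.~Cheraghi, \emph{Topology of irrationally indifferent attractors}, arXiv:1706.02678.

\bibitem[Ch]{Ch} A.~Ch\'eritat, \emph{Ghys-like models providing trick for a class of simple maps}, arXiv:math/0410003.

\bibitem[CE]{CE} A.~Ch\'eritat and A.~Epstein, \emph{Bounded type Siegel disks of finite type maps with few singular values}, Sci. China Math. 61 (2018), 2139--2156.

\bibitem[DLZ]{DLZ} D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

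\bibitem[DL]{DL} D.~Dudko and M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[FYZ]{FYZ} Fu, Yang and Zhang, \emph{Access to infinity from invariant Siegel disks of exponential maps}, arXiv:2612.34633.

\bibitem[Ge]{Ge} L.~Geyer, \emph{Brjuno optimality and small cycles for rational maps and meromorphic functions of finite type}, arXiv:2612.29380.

\bibitem[He]{He} M.~Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. 99 (1985), 593--612.

\bibitem[JF]{JF} A.~Jov\'e and N.~Fagella, \emph{Boundary dynamics in unbounded Fatou components}, arXiv:2307.11384.

\bibitem[dMvS]{dMvS} W.~de Melo and S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[PM]{PM} R.~P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997), 243--294; and \emph{On quasi-invariant curves}, Ast\'erisque 416 (2020).

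\bibitem[Re1]{Re1} L.~Rempe, \emph{Dynamics of exponential maps}, doctoral thesis, Kiel, 2003.

\bibitem[Re2]{Re2} L.~Rempe, \emph{On a question of Herman, Baker and Rippon concerning Siegel disks}, Bull. London Math. Soc. 36 (2004); arXiv:math/0307174.

\bibitem[Re3]{Re3} L.~Rempe, \emph{A landing theorem for periodic rays of exponential maps}, Proc. Amer. Math. Soc. 134 (2006); arXiv:math/0307371.

\bibitem[SY]{SY} M.~Shishikura and F.~Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, J. Eur. Math. Soc. 27 (2025), 4501--4562.

\bibitem[Sw]{Sw} G.~\'Swi\c{a}tek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988), 109--128.

\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, Lecture Notes in Math. 1784, Springer, 2002, 125--173.

\bibitem[Zh]{Zh} G.~Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011), 421--466.

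\end{thebibliography}

\end{document}
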